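\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ess}{\mathrm{ess}}

\title{On hyperbolic manifolds and towers of coverings\\
with spectrum of measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold with large fundamental group has an infinite tower of finite coverings all of whose Laplace eigenvalues lie in one closed set of Lebesgue measure zero. The metric is arbitrary and is never changed. As a consequence, in every dimension $n\ge 2$ there is a complete manifold of constant curvature $-1$, infinite volume and positive injectivity radius whose essential spectrum has measure zero.
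\end{abstract}

\section{Introduction}

A basic problem about a noncompact complete Riemannian manifold is how far its curvature at infinity determines the essential spectrum of its Laplacian. Donnelly \cite{d} showed that an $n$-dimensional Hadamard manifold whose curvature tends to $-1$ has essential spectrum $[(n-1)^2/4,\infty)$. Kumura found that an averaged one-sided convergence of the Ricci curvature is enough to produce this half-line. A special case of his theorem reads as follows.

\begin{thm}[\cite{ku}]
Let $X$ be a complete $n$-dimensional manifold, and let $U$ be an open set with compact smooth boundary whose outward normal exponential map is a diffeomorphism onto $X-U$. Put $r=\mathrm{dist}(\partial U,\cdot)$ and $d\mu=e^{-(n-1)r}dv$ on $X-U$. Assume that $\mu(X-U)=\infty$, that $\Delta r$ is bounded below, and that for some $p>n/2$ the $\mu$-average of
$$\{-(n-1)-\mathrm{Ric}(\nabla r,\nabla r)\}_+^p$$
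over $\{0<r<t\}$ tends to zero as $t\to\infty$. Then $\sigma_{\ess}(-\Delta)\supset[(n-1)^2/4,\infty)$.
\end{thm}

When the Ricci curvature is asymptotically nonnegative, nothing else needs to be assumed: Lu and Zhou \cite{lz} proved that the spectrum is $[0,\infty)$. For $\mathrm{Ric}\ge-(n-1)$, Mari, Ranieri, Sampaio and Vit\'orio \cite{mrsv} obtained the half-line when the bottom of the spectrum equals $(n-1)^2/4$. They asked whether infinite volume alone forces the spectrum to contain some half-line \cite[Question 1]{mrsv}.

Gaps in the essential spectrum have been constructed by designing the metric. Post \cite{po} and Schoen and Tran \cite{st} obtained any finite number of gaps with bounded geometry, and so disproved the conjectures on connectedness made in \cite{lz} and \cite{cl}. Lott \cite{lo} obtained infinitely many gaps on surfaces of finite area with curvature close to $-1$. These constructions leave open whether the convergence of the curvature to a negative constant has, by itself, any effect on the spectrum.

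In this paper we show that it does not force a single interval into the spectrum, even if the curvature is exactly constant. This follows from a theorem on coverings in which the metric is given in advance.

To state it, recall that a group is \emph{large} if some subgroup of finite index maps onto a nonabelian free group. All coverings in the statements are connected and carry the lifted metric. We write $\sigma^q(N)$ for the spectrum of the Hodge Laplacian on $q$-forms of $N$, so that $\sigma^0(N)$ is the spectrum of $-\Delta$ on functions. Lebesgue measure is denoted by $|\cdot|$.

\begin{thm}\label{main}
Let $M$ be a closed connected Riemannian manifold with large fundamental group. Then there is a tower of finite coverings
$$M\leftarrow M_1\leftarrow M_2\leftarrow\cdots,\qquad \mathrm{Vol}(M_j)\to\infty,$$
such that, for every degree $q$, the closed set
$$\Sigma^q=\overline{\bigcup_{j\ge1}\sigma^q(M_j)}$$
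has Lebesgue measure zero. Moreover, there is a noncompact manifold $X$ which covers every $M_j$ and satisfies $\sigma^q(X)=\sigma^q_{\ess}(X)=\Sigma^q$ for every $q$.
\end{thm}

Thus almost every $\lambda$ has a neighborhood which contains no eigenvalue of any $M_j$. The essential spectrum of $X$ is unbounded and nowhere dense, so it has infinitely many gaps above any given level, and $X$ has no absolutely continuous spectrum.

We comment on the assumption. The fundamental group is large for every closed hyperbolic surface, and for every closed hyperbolic $3$-manifold by Agol \cite{ag}. By Lubotzky \cite{lu}, closed hyperbolic manifolds with large fundamental group exist in every dimension. Largeness passes to subgroups of finite index, and residual finiteness gives finite coverings of arbitrarily large injectivity radius. Hence Theorem \ref{main} implies the following.

\begin{thm}\label{hyp}
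For every $n\ge2$ and $R>0$ there is a complete $n$-dimensional manifold of constant curvature $-1$, infinite volume and injectivity radius at least $R$ whose spectrum has measure zero, on functions and on forms of every degree. If $n=2$ or $3$, every closed hyperbolic $n$-manifold is covered by such a manifold.
\end{thm}

In particular, the question of \cite{mrsv} has a negative answer even among hyperbolic manifolds.

Some assumption on the fundamental group is needed in Theorem \ref{main}. Every noncompact covering of a flat torus has spectrum $[0,\infty)$. A noncompact covering of a closed locally symmetric space of a simple Lie group of rank at least two contains embedded balls of every radius, by Fraczyk and Gelander \cite{fg}. Its spectrum therefore contains that of the symmetric space, which is a half-line.

The same construction gives thin spectrum in the presence of a cocompact group action and a positive bottom.

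\begin{prop}\label{normal}
Let $M$ be as in Theorem \ref{main}, and let $\Lambda,\varepsilon>0$. Then some finite covering of $M$ has an infinite normal covering $X'$ such that
$$\inf\sigma^0(X')>0,\qquad |\sigma^q(X')\cap[0,\Lambda]|<\varepsilon\quad\mbox{for all }q.$$
\end{prop}

The closest earlier results concern graphs and one-dimensional operators. Koll\'ar and Sarnak \cite{ks} studied the sets which can be avoided by the spectra of infinitely many cubic graphs, and Theorem \ref{main} produces such sets, of full measure, for manifolds. Recursively built Schreier graphs with Cantor spectrum appear in \cite{bg,gln}, where the spectrum is analysed for particular operators. Spectra of measure zero are obtained by periodic approximation in \cite{av,dfl}, by perturbing a potential.

We also use recursively built graphs and periodic approximation. However, we can neither compute the spectrum nor perturb the operator, and the number of propagating modes is unbounded at high energy. The main step is Lemma \ref{contract}, which reduces the total band width of a periodic covering by a universal factor. The reason it works is as follows. Close a half-infinite periodic covering with a cap, so that every wave is reflected. A classical linear relation among the permutation representations of the Klein four-group then forces one of four coverings of the capped manifold to reflect a definite proportion of the waves, although it has several ends. The link between band width and transmission goes back to Thouless; see \cite{bjlp}. Lemma \ref{count} is a form of the dimension count of Landau and Pollak \cite{lp}.

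Finally, we note that $0\in\sigma^0(X)$ in Theorem \ref{main}. We do not decide whether a hyperbolic manifold with positive bottom of the spectrum must have a half-line in its spectrum.

\section{Proof}

Theorem \ref{main} and Proposition \ref{normal} will be deduced from five lemmas. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm. For a bounded self-adjoint operator $A$ on a separable Hilbert space, we put
$$w(A)=\int_{\mathbf R}m_A(\lambda)\,d\lambda,$$
where $m_A$ is the multiplicity function of the absolutely continuous part of $A$. A self-adjoint trace class perturbation does not change the essential spectrum (Weyl). It also preserves the absolutely continuous part up to unitary equivalence (Kato--Rosenblum), and hence preserves $w(A)$. For these facts and for analytic perturbation theory, see \cite{ka}.

Let $G=\{1,b,c,bc\}$ be the Klein four-group, and let
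$$\Gamma=\langle a\mid a^2=1\rangle * G.$$
We denote by $|\gamma|$ the word length with respect to the involutions $a,b,c$. A nonabelian free group has a subgroup of finite index which maps onto $\Gamma$. So, after replacing $M$ by a finite covering, we may fix a surjection $\pi_1(M)\to\Gamma$. Let $\widehat M$ be the corresponding normal covering.

By a \emph{graph} we mean a countable set $V$ with an action of $\Gamma$. It is \emph{connected} if the action is transitive. It defines a covering $M_V=(\widehat M\times V)/\Gamma$ of $M$, which is connected if $V$ is. It also defines a representation on $\ell^2(V)$ by $\pi_V(\gamma)\delta_v=\delta_{\gamma v}$.

For a unitary representation $\pi$ of $\Gamma$, let $H_\pi$ be the Hodge Laplacian of $M$ on forms of all degrees with coefficients in the associated flat bundle. For $\pi=\pi_V$, this is the Hodge Laplacian of $M_V$.

\begin{lem}\label{heat}
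There are trace class operators $K_\gamma$ $(\gamma\in\Gamma)$ on a Hilbert space $\HH$ such that
\begin{equation}\label{decay}
\sum_\gamma e^{R|\gamma|}\|K_\gamma\|_1<\infty\qquad\mbox{for every }R>0,
\end{equation}
and such that, for every unitary representation $\pi$, the operator $e^{-H_\pi}$ is unitarily equivalent to
$$K_\pi=\sum_\gamma K_\gamma\otimes\pi(\gamma).$$
If $\pi$ and $\pi'$ act on the same space and $\pi(s)-\pi'(s)$ has finite rank for $s=a,b,c$, then $K_\pi-K_{\pi'}$ is of trace class.
\end{lem}

\begin{proof}
Let $D$ be a bounded measurable fundamental domain in $\widehat M$, and let $\HH$ be the space of $L^2$ forms on $D$. Let $k_t$ be the heat kernel on forms of $\widehat M$. Define $K_\gamma$ and $L_\gamma$ by the kernels $k_1(x,\gamma y)$ and $k_{1/2}(x,\gamma y)$ on $D\times D$.

A form with coefficients in the flat bundle is a vector-valued form $u$ on $\widehat M$ with $u(\gamma x)=\pi(\gamma)u(x)$. Splitting the integral $\int_{\widehat M}k_1(x,y)u(y)\,dy$ over the translates of $D$ gives the formula for $K_\pi$.

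The scalar heat kernel has a Gaussian upper bound \cite{cly}. By the Bochner formula, the same is true of $k_{1/2}$. Since $\Gamma$ is quasi-isometric to $\widehat M$, we get $\|L_\gamma\|_2\le Ce^{-|\gamma|^2/C}$. The semigroup law gives $K_\gamma=\sum_\eta L_\eta L_{\eta^{-1}\gamma}$, and (\ref{decay}) follows. The last assertion follows from
$$\|\pi(\gamma)-\pi'(\gamma)\|_1\le|\gamma|\max_s\|\pi(s)-\pi'(s)\|_1.\qedhere$$
\end{proof}

We abbreviate $K_{\pi_V}$ to $K_V$. The map $\lambda\mapsto e^{-\lambda}$ and its inverse preserve null sets, so we may work with these bounded operators. We next describe the graphs that will be used.

A \emph{marked graph} is a graph $B$ with a vertex $o$ fixed by $G$ and a vertex $p$ fixed by $a$. For any graph $\Omega$, let $B[\Omega]$ be the set $B\times\Omega$ with the action
$$a(p,\omega)=(p,a\omega),\qquad h(o,\omega)=(o,h\omega)\quad(h\in G),$$
and $s(v,\omega)=(sv,\omega)$ for $s\in\{a\}\cup G$ in all other cases. The vertex $p$ is not needed if $a$ acts trivially on $\Omega$, and $o$ is not needed if $G$ acts trivially on $\Omega$.

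The projection $B[\Omega]\to B$ is equivariant, and $B[\Omega]$ is connected if $B$ and $\Omega$ are. If $\Omega$ is marked, we mark $B[\Omega]$ by $(o,o)$ and $(p,p)$. It is immediate from the definition that
\begin{equation}\label{assoc}
B[\Omega][\Omega']=B[\Omega[\Omega']].
\end{equation}

For a subgroup $S\subset G$, we regard $G/S$ as a graph on which $a$ acts trivially. If $S$ is proper, let $e$ be the identity coset, and fix a coset $g\ne e$. We define two more families of graphs.

\begin{itemize}
\item For an interval $I\subset\Z$, let $L_S(I)=(G/S)\times I$. The group $G$ acts on the first factor. The element $a$ exchanges $(g,l)$ and $(e,l+1)$ whenever $l,l+1\in I$, and fixes the other vertices.
\item For $2\le m\le\infty$, let $C_S^m$ be obtained from $L_S(\{l:1\le l\le m\})$ by adding a vertex $o$ which is fixed by $G$ and which $a$ exchanges with $(e,1)$. For finite $m$, we mark $C_S^m$ by $o$ and $p=(g,m)$.
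\end{itemize}

These graphs are connected. Put $\N=\{1,2,\dots\}$. The map $(x,l)\mapsto(gx,1-l)$ is an automorphism of $L_S(\Z)$, and it shows that $L_S(\Z-\N)\cong L_S(\N)$.

For a finite marked graph $B$ and a proper subgroup $S$, we define the \emph{total band width}
$$\beta(B,S)=w\bigl(K_{B[L_S(\Z)]}\bigr).$$
To compute it, let $P$ be the projection of $\ell^2(B[G/S])$ onto $\ell^2(B\times\{e\})$. For real $\theta$, define a representation $\pi_\theta$ on $\ell^2(B[G/S])$ as follows. The operator $\pi_\theta(a)$ exchanges $\delta_{(p,e)}$ and $\delta_{(p,g)}$, and agrees with $\pi_{B[G/S]}(a)$ on the other basis vectors. For $h\in G$,
\begin{equation}\label{gauge}
\pi_\theta(h)=e^{-i\theta P}\pi_{B[G/S]}(h)e^{i\theta P}.
\end{equation}
Note that $\pi_\theta(a)$ does not depend on $\theta$. We put $K(\theta)=K_{\pi_\theta}$.

\begin{lem}\label{floquet}
The number $\beta=\beta(B,S)$ is finite and has the following properties.
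\begin{enumerate}[(i)]
\item $|\sigma(K_{B[L_S(\Z)]})|\le\beta$.
\item $w(K_{B[C_S^\infty]})=\beta/2$.
\item For every $t>0$,
$$\beta\le\int_0^{2\pi}\Bigl\|\frac1t\int_0^te^{i\tau K(\theta)}K'(\theta)e^{-i\tau K(\theta)}d\tau\Bigr\|_1d\theta .$$
\end{enumerate}
\end{lem}

\begin{proof}
Take the Fourier transform in $l\in\Z$. In the fibre over $\theta$, the element $a$ sends $\delta_{(p,g)}$ to $e^{i\theta}\delta_{(p,e)}$ and $\delta_{(p,e)}$ to $e^{-i\theta}\delta_{(p,g)}$. Otherwise $a$ and $G$ act as on $B[G/S]$. Conjugation by $e^{-i\theta P}$ turns this representation into $\pi_\theta$. Thus $K_{B[L_S(\Z)]}$ is the direct integral of the operators $K(\theta)$ over $[0,2\pi]$.

By Lemma \ref{heat}, $K(\theta)$ is positive, injective and real analytic in trace norm. Its ordered eigenvalues $\mu_1(\theta)\ge\mu_2(\theta)\ge\cdots$ are therefore continuous and piecewise analytic, and they tend to zero uniformly. The direct integral is equivalent to the direct sum of the multiplications by $\mu_k$ on $L^2(0,2\pi)$.

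An interval on which $\mu_k$ is constant contributes only an eigenvalue. An interval on which it is strictly monotone contributes absolutely continuous spectrum of multiplicity one on its image. Hence
$$\beta=\sum_k\int_0^{2\pi}|\mu_k'(\theta)|\,d\theta .$$
The spectrum consists of $0$ and the ranges of the $\mu_k$, so (i) holds.

For all but countably many $\theta$, analytic perturbation theory gives an orthonormal basis of eigenvectors $f_k$ of $K(\theta)$ with $\mu_k'(\theta)=\langle K'(\theta)f_k,f_k\rangle$. The average in (iii) has the same diagonal entries as $K'(\theta)$ in this basis. The sum of their absolute values is at most the trace norm of the average. This proves (iii) and the finiteness of $\beta$.

Up to changing the action at finitely many vertices, $B[L_S(\Z)]$ is the disjoint union of two copies of $B[L_S(\N)]$. In the same sense, $B[C_S^\infty]$ is the disjoint union of $B$ and one such copy. Since $K_B$ is compact, (ii) follows from Lemma \ref{heat} and the Kato--Rosenblum theorem.
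\end{proof}

The next lemma says that a trace class operator sees only about $w(A)t/2\pi$ states during a long time $t$.

\begin{lem}\label{count}
Let $A$ be a bounded self-adjoint operator with $w(A)<\infty$. Let $R_1,\dots,R_k$ be trace class operators on the same space, and let $\varepsilon>0$. Then, for every sufficiently large $t$, there is an orthogonal projection $Q$ such that
$$\mathrm{rank}\,Q\le\Bigl(\frac{w(A)}{2\pi}+\varepsilon\Bigr)t,\qquad
\|R_le^{-i\tau A}(1-Q)\|_1\le\varepsilon$$
for all $l$ and all $\tau\in[0,t]$.
\end{lem}

\begin{proof}
Represent $A$ as multiplication by $\lambda$ on a countable sum $\bigoplus_jL^2(\nu_j)$. We may take the finite measures $\nu_j$ to be the restrictions of Lebesgue measure to the sets $\{m_A\ge1\},\{m_A\ge2\},\dots$, together with some singular measures. Choose open sets $O_j$ carrying $\nu_j$ with $\sum_j|O_j|\le w(A)+\varepsilon$.

Consider the functions $\varphi\in C_0^\infty(J)$, where $J$ is a component of some $O_j$, as vectors in the $j$th summand. They span a dense subspace. So each $R_l$ is within $\varepsilon/2$, in trace norm, of a finite sum of operators $\langle\,\cdot\,,\varphi\rangle f$. It therefore suffices to make
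$$\sup_{0\le\tau\le t}\|(1-Q)e^{i\tau A}\varphi\|$$
smaller than a prescribed number for finitely many such $\varphi$.

Expand $e^{i\tau\lambda}\varphi(\lambda)$ in a Fourier series on $J$. Its coefficient at the frequency $\xi\in(2\pi/|J|)\Z$ is $|J|^{-1}\widehat\varphi(\xi-\tau)$, and $\widehat\varphi$ decreases rapidly. Hence the terms with $\xi\notin[-\Xi,t+\Xi]$ have a sum which tends to zero as $\Xi\to\infty$, uniformly in $\lambda\in J$, in $t$ and in $\tau\in[0,t]$. The sum is then also small in $L^2(\nu_j)$.

Fix $\Xi$ large. Let $Q$ be the projection onto the span of the vectors $1_Je^{i\xi\lambda}\in L^2(\nu_j)$ with $\xi\in[-\Xi,t+\Xi]$, taken over the finitely many pairs $(j,J)$ that occur. Its rank is at most
$$\sum_{(j,J)}\Bigl(\frac{|J|(t+2\Xi)}{2\pi}+1\Bigr)\le\frac{w(A)+\varepsilon}{2\pi}\,t+O(1),$$
which gives the required bound for large $t$.
\end{proof}

We come to the main step.

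\begin{lem}\label{contract}
Let $B$ be a finite marked graph, $S$ a proper subgroup of $G$, and $\eta>0$. Then there is a proper subgroup $S'$ of $G$ such that, for all sufficiently large $m$,
$$\beta\bigl(B[C_S^m],S'\bigr)\le\frac{99}{100}\,\beta(B,S)+\eta .$$
\end{lem}

\begin{proof}
Put $\beta=\beta(B,S)$, $B^m=B[C_S^m]$ and $B^\infty=B[C_S^\infty]$. For a proper subgroup $S'$, put $W=B^\infty[G/S']$, and let $P$ be the projection onto the sheet $B^\infty\times\{e\}$.

\medskip
\noindent\emph{Step 1.} We claim that, for every $S'$ and every $t>0$,
\begin{equation}\label{step1}
\limsup_{m\to\infty}\beta(B^m,S')\le\frac{2\pi}{t}\,\bigl\|[P,e^{-itK_W}]\bigr\|_1 .
\end{equation}

As a set, $B^m[G/S']$ is contained in $W$. Let $\pi_{\theta,m}$ be the representation attached to $(B^m,S')$ by (\ref{gauge}), extended to $\ell^2(W)$ by the trivial representation on the complement. Put $K_m(\theta)=K_{\pi_{\theta,m}}$. The extension adds a summand independent of $\theta$, so it does not change the right side of Lemma \ref{floquet}\,(iii).

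Put $\pi_{\theta,\infty}=e^{-i\theta P}\pi_We^{i\theta P}$. Since $\pi_W(a)$ commutes with $P$, we have $\pi_{\theta,m}(s)\to\pi_{\theta,\infty}(s)$ strongly for $s=a,b,c$. The derivative $\partial_\theta\pi_{\theta,m}(s)$ vanishes for $s=a$. For $s=b,c$ it involves only the vertices above $o$. It equals $\partial_\theta\pi_{\theta,\infty}(s)$ and has trace norm at most $2$.

By the product rule, $\partial_\theta\pi_{\theta,m}(\gamma)$ has trace norm at most $2|\gamma|$ and converges in trace norm to $\partial_\theta\pi_{\theta,\infty}(\gamma)$. Using (\ref{decay}), we obtain
\begin{align*}
K_m(\theta)&\to e^{-i\theta P}K_We^{i\theta P}&&\mbox{strongly},\\
K_m'(\theta)&\to e^{-i\theta P}\,i[K_W,P]\,e^{i\theta P}&&\mbox{in trace norm},
\end{align*}
with bounds uniform in $m$ and $\theta$. Thus the integrand in Lemma \ref{floquet}\,(iii) converges boundedly to
$$\Bigl\|\frac1t\int_0^te^{i\tau K_W}\,i[K_W,P]\,e^{-i\tau K_W}d\tau\Bigr\|_1
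=\frac1t\bigl\|e^{itK_W}Pe^{-itK_W}-P\bigr\|_1 .$$
This proves (\ref{step1}).

\medskip
\noindent\emph{Step 2.} For each of the four characters $\chi$ of $G$, define a representation $\pi_\chi$ on $\ell^2(B^\infty)$ by changing $\pi_{B^\infty}$ only through the rule
$$\pi_\chi(h)\delta_o=\chi(h)\delta_o\qquad(h\in G).$$
Put $A_\chi=K_{\pi_\chi}$ and $U_\chi(\tau)=e^{-i\tau A_\chi}$. The index $1$ will denote the trivial character. By Lemmas \ref{heat} and \ref{floquet}, each $A_\chi-A_1$ is of trace class, and $w(A_1)=\beta/2$.

Let $\varepsilon>0$. Apply Lemma \ref{count} to $A_1$ and to $-A_1$, with the operators $A_\chi-A_1$, and fix a large $t$. We obtain projections $Q_+$ and $Q_-$ of ranks
$$N_\pm\le\Bigl(\frac{\beta}{4\pi}+\varepsilon\Bigr)t .$$
Duhamel's formula
$$U_\chi(t)-U_1(t)=-i\int_0^tU_\chi(t-\tau)(A_\chi-A_1)U_1(\tau)\,d\tau$$
and its analogue for $-t$ give
\begin{equation}\label{duh}
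\bigl\|(U_\chi(\pm t)-U_1(\pm t))(1-Q_\pm)\bigr\|_1\le\varepsilon t\qquad\mbox{for every }\chi .
\end{equation}

Now let $S'$ be any proper subgroup, and let $d\in\{2,4\}$ be its index. The Fourier transform on $G/S'$ identifies $K_W$ with $\bigoplus A_\chi$, where $\chi$ runs over the $d$ characters trivial on $S'$. The inclusion of the sheet $B^\infty\times\{e\}$ becomes the isometry
$$\iota f=d^{-1/2}(f,\dots,f),$$
and $P=\iota\iota^*$. Put
$$D_\pm=(1-P)e^{\mp itK_W}\iota,\qquad
T_{S'}=\iota^*e^{-itK_W}\iota=\frac1d\sum_{\chi|_{S'}=1}U_\chi(t).$$
Writing the commutator as the difference of its two off-diagonal blocks, we have
\begin{equation}\label{blocks}
\bigl\|[P,e^{-itK_W}]\bigr\|_1\le\|D_+\|_1+\|D_-\|_1 .
\end{equation}

Since $(1-P)\iota=0$, we may write
$$D_\pm=(1-P)\bigl(e^{\mp itK_W}\iota-\iota U_1(\pm t)\bigr).$$
So (\ref{duh}) gives $\|D_\pm(1-Q_\pm)\|_1\le2\varepsilon t$. On the range of $Q_-$ we use the trivial bound $\|D_-Q_-\|_1\le N_-$. On the range of $Q_+$, unitarity gives
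$$\|D_+Q_+\|_2^2=N_+-\|T_{S'}Q_+\|_2^2 .$$
By the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{step2}
\|D_+\|_1+\|D_-\|_1\le N_+^{1/2}\bigl(N_+-\|T_{S'}Q_+\|_2^2\bigr)^{1/2}+N_-+4\varepsilon t .
\end{equation}

\medskip
\noindent\emph{Step 3.} It remains to choose $S'$. Each nontrivial character of $G$ is trivial on exactly one of the three subgroups of order two. Therefore
$$U_1(t)=T_{\langle b\rangle}+T_{\langle c\rangle}+T_{\langle bc\rangle}-2\,T_{\{1\}} .$$
Since $\|U_1(t)Q_+\|_2=N_+^{1/2}$, at least one of these four proper subgroups satisfies
$$\|T_{S'}Q_+\|_2\ge\frac15N_+^{1/2}.$$
For this $S'$, the inequalities (\ref{step1}), (\ref{blocks}) and (\ref{step2}) give
$$\limsup_{m\to\infty}\beta(B^m,S')\le\frac{1+\sqrt{24/25}}{2}\,\beta+12\pi\varepsilon .$$
The coefficient of $\beta$ is smaller than $99/100$. Taking $12\pi\varepsilon<\eta$ completes the proof.
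\end{proof}

The last lemma ensures that the later stages of the construction cannot fill the gaps already obtained. Put $c_0=\frac\pi2\sum_\gamma|\gamma|\,\|K_\gamma\|$.

\begin{lem}\label{local}
Let $B$ be a finite marked graph and $S$ a proper subgroup of $G$. There is a compact set $Z(B,S)\subset\mathbf R$ with $|Z(B,S)|\le\beta(B,S)$ and with the following property. For every finite $m\ge2$ and every graph $\Omega$, each point of the spectrum of $K_{B[C_S^m][\Omega]}$ lies within distance $c_0/(m-1)$ of $Z(B,S)$.
\end{lem}

\begin{proof}
Let $Z=Z(B,S)$ be the union of the spectra of $K_Y$, where $Y$ runs over the seven graphs
\begin{equation}\label{models}
B[L_S(\Z)],\qquad B[L_S(\N)],\qquad B[C_S^\infty][G/S']\quad(S'\mbox{ any subgroup of }G).
\end{equation}
Up to changing the action at finitely many vertices, each of them is a finite disjoint union of copies of $B[L_S(\N)]$ and $B$. By Weyl's theorem, their essential spectra are all contained in $\sigma(K_{B[L_S(\Z)]})$. The rest of $Z$ is countable. So Lemma \ref{floquet}\,(i) gives $|Z|\le\beta(B,S)$.

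Let $V=B[C_S^m][\Omega]$. Let $\Omega_G$ denote $\Omega$ with the action of $a$ made trivial, and let $\Omega_a$ denote $\Omega$ with the action of $G$ made trivial. We compare $V$ with the two graphs
$$V'=B[C_S^\infty][\Omega_G],\qquad V''=B[L_S(\{l\le m\})][\Omega_a].$$
In the second, the marked vertex fixed by $a$ is $(p,(g,m))$.

Splitting $\Omega$ into $G$-orbits shows that $V'$ is a disjoint union of graphs of the third kind in (\ref{models}). Splitting $\Omega$ into $a$-orbits, and using the symmetry of $L_S(\Z)$, shows that $V''$ is a disjoint union of graphs of the first two kinds. Hence, for the disjoint union $Y=V'\sqcup V''$, we have $\sigma(K_Y)\subset Z$.

Define the level $l(v)$ of $v\in V=B\times C_S^m\times\Omega$ to be $l$ if its middle coordinate is $(x,l)$, and $0$ if its middle coordinate is $o$. A generator $s\in\{a,b,c\}$ changes the level by at most one. Each $v$ is also a vertex $v'$ of $V'$. If $l(v)\ge1$, it is also a vertex $v''$ of $V''$. The definitions give
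\begin{equation}\label{agree}
(sv)'=sv'\quad\mbox{if }l(v)<m,\qquad (sv)''=sv''\quad\mbox{if }l(v)\ge2 .
\end{equation}

Put
$$\alpha(v)=\frac\pi2\cdot\frac{\max\{l(v)-1,0\}}{m-1},$$
and define an isometry $J:\ell^2(V)\to\ell^2(Y)$ by
$$J\delta_v=\cos\alpha(v)\,\delta_{v'}+\sin\alpha(v)\,\delta_{v''}.$$
Terms with coefficient zero are omitted. The cosine vanishes at level $m$, and the sine vanishes at levels $0$ and $1$. So (\ref{agree}) yields
\begin{align*}
(J\pi_V(s)-\pi_Y(s)J)\delta_v={}&(\cos\alpha(sv)-\cos\alpha(v))\,\delta_{(sv)'}\\
&+(\sin\alpha(sv)-\sin\alpha(v))\,\delta_{(sv)''}.
\end{align*}
These vectors are orthogonal for different $v$, and they have norm at most $\pi/(2(m-1))$. Telescoping along words and summing over $\gamma$, we get
$$\|(1\otimes J)K_V-K_Y(1\otimes J)\|\le\frac{c_0}{m-1}.$$
Applying this to approximate eigenvectors of $K_V$ proves the lemma.
\end{proof}

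\noindent{\it Proof of Theorem \ref{main}.}
Let $B_1$ be the marked graph with one vertex, and let $S_1=\{1\}$. Suppose that $B_j$ and $S_j$ have been chosen, and put $\beta_j=\beta(B_j,S_j)$. Let $S_{j+1}$ be the subgroup given by Lemma \ref{contract} with $\eta=2^{-j}$. Choose $m_j\ge2$ so large that the following two conditions hold.
\begin{enumerate}[(i)]
\item The graph $B_{j+1}=B_j[C_{S_j}^{m_j}]$ satisfies
$$\beta(B_{j+1},S_{j+1})\le\frac{99}{100}\beta_j+2^{-j}.$$
\item The closed neighborhood $Z_j$ of $Z(B_j,S_j)$ of radius $c_0/(m_j-1)$ satisfies
$$|Z_j|\le\beta_j+2^{-j}.$$
\end{enumerate}
Condition (ii) can be met because $Z(B_j,S_j)$ is compact. By (i) we have $\beta_j\to0$, and hence $|Z_j|\to0$.

The graphs $B_j$ are finite and connected, their cardinalities $\#B_j$ tend to infinity, and $B_{j+1}$ maps equivariantly onto $B_j$. Thus the manifolds $M_j=M_{B_j}$ form a tower, and their spectra increase with $j$.

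By (\ref{assoc}), every $B_k$ with $k>j$ has the form $B_{j+1}[\Omega]$. Lemma \ref{local} therefore gives $\sigma(K_{B_k})\subset Z_j$ for $k>j$. Since the spectra increase, this holds for all $k$. Consequently the closure of $\bigcup_k\sigma(K_{B_k})$ is contained in every $Z_j$, and so it has measure zero. This proves that $|\Sigma^q|=0$ for every $q$.

To construct $X$, identify $B_j$ with the subset $B_j\times\{o\}$ of $B_{j+1}$. The two actions of the generators agree on $B_j$, except that $a$ fixes the marked vertex $p_j$ in $B_j$ and moves it in $B_{j+1}$. Also $p_{j+1}\notin B_j$. So the actions stabilize at each vertex and define an infinite connected graph $V=\bigcup_jB_j$. The projections $B_{j+1}\to B_j$ restrict to the identity on $B_j$, and hence give equivariant maps $V\to B_j$. Thus $X=M_V$ is noncompact and covers every $M_j$.

Fix $q$, and restrict all operators to forms of degree $q$. For a finitely supported vector $f$, we have $K_{B_k}f\to K_Vf$. Applying this to approximate eigenvectors of $K_V$ gives $\sigma^q(X)\subset\Sigma^q$.

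Conversely, let $u:B_j\to\HH$ be an eigenvector of $K_{B_j}$ with eigenvalue $\mu$. Its pull-back $u_k$ to $B_k$ is an eigenvector of $K_{B_k}$ for $k>j$. Extend $u_k$ by zero to $V$. The two actions of $\gamma$ differ on at most $|\gamma|$ vertices of $B_k$, so
$$\|(K_V-\mu)u_k\|\le2\max_v\|u(v)\|\sum_\gamma|\gamma|\,\|K_\gamma\|.$$
On the other hand, $\|u_k\|^2=(\#B_k/\#B_j)\|u\|^2\to\infty$, while the values of $u_k$ remain bounded. Hence $u_k/\|u_k\|$ tends weakly to zero and is a Weyl sequence for $\mu$. Since the essential spectrum is closed, we obtain $\Sigma^q\subset\sigma^q_{\ess}(X)$. \hfill$\Box$

\bigskip
\noindent{\it Proof of Proposition \ref{normal}.}
Let $\Gamma$ act on itself by left multiplication. With $B_j$ as above, let $X'$ be the covering defined by the connected graph $B_{j+1}[\Gamma]$. Right multiplication on the second factor shows that $X'$ is a normal covering of $M_{j+1}$ with group $\Gamma$.

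This group is not amenable. The bottom of the spectrum of a normal covering of a closed manifold vanishes only if the covering group is amenable \cite{br}, so $\inf\sigma^0(X')>0$.

By Lemma \ref{local}, the set $e^{-\sigma^q(X')}$ is contained in $Z_j$. Therefore
$$|\sigma^q(X')\cap[0,\Lambda]|\le e^{\Lambda}|Z_j|,$$
which is less than $\varepsilon$ for large $j$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{ag} I.~Agol,
\textit{The virtual Haken conjecture} (with an appendix by I.~Agol, D.~Groves and J.~Manning),
Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{av} A.~Avila,
\textit{On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators},
Comm. Math. Phys. \textbf{288} (2009), 907--918.

\bibitem{bg} L.~Bartholdi and R.~Grigorchuk,
\textit{On the spectrum of Hecke type operators related to some fractal groups},
Proc. Steklov Inst. Math. \textbf{231} (2000), 1--41.

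\bibitem{br} R.~Brooks,
\textit{The bottom of the spectrum of a Riemannian covering},
J. Reine Angew. Math. \textbf{357} (1985), 101--114.

\bibitem{bjlp} L.~Bruneau, V.~Jak\v si\'c, Y.~Last and C.-A.~Pillet,
\textit{Landauer--B\"uttiker and Thouless conductance},
Comm. Math. Phys. \textbf{338} (2015), 347--366.

\bibitem{cl} N.~Charalambous and Z.~Lu,
\textit{On the spectrum of the Laplacian},
Math. Ann. \textbf{359} (2014), 211--238.

\bibitem{cly} S.~Y.~Cheng, P.~Li and S.-T.~Yau,
\textit{On the upper estimate of the heat kernel of a complete Riemannian manifold},
Amer. J. Math. \textbf{103} (1981), 1021--1063.

\bibitem{dfl} D.~Damanik, J.~Fillman and M.~Lukic,
\textit{Limit-periodic continuum Schr\"odinger operators with zero measure Cantor spectrum},
J. Spectr. Theory \textbf{7} (2017), 1101--1118.

\bibitem{d} H.~Donnelly,
\textit{On the essential spectrum of a complete Riemannian manifold},
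Topology \textbf{20} (1981), 1--14.

\bibitem{fg} M.~Fraczyk and T.~Gelander,
\textit{Infinite volume and infinite injectivity radius},
Ann. of Math. \textbf{197} (2023), 389--421.

\bibitem{gln} R.~Grigorchuk, D.~Lenz and T.~Nagnibeda,
\textit{Spectra of Schreier graphs of Grigorchuk's group and Schroedinger operators with aperiodic order},
Math. Ann. \textbf{370} (2018), 1607--1637.

\bibitem{ka} T.~Kato,
\textit{Perturbation Theory for Linear Operators},
2nd ed., Springer, Berlin, 1976.

\bibitem{ks} A.~Koll\'ar and P.~Sarnak,
\textit{Gap sets for the spectra of cubic graphs},
Comm. Amer. Math. Soc. \textbf{1} (2021), 1--38.

\bibitem{ku} H.~Kumura,
\textit{On the essential spectrum of the Laplacian and vague convergence of the curvature at infinity},
arXiv:math/0505523.

\bibitem{lp} H.~J.~Landau and H.~O.~Pollak,
\textit{Prolate spheroidal wave functions, Fourier analysis and uncertainty III},
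Bell System Tech. J. \textbf{41} (1962), 1295--1336.

\bibitem{lo} J.~Lott,
\textit{On the spectrum of a finite-volume negatively-curved manifold},
Amer. J. Math. \textbf{123} (2001), 185--205.

\bibitem{lz} Z.~Lu and D.~Zhou,
\textit{On the essential spectrum of complete non-compact manifolds},
J. Funct. Anal. \textbf{260} (2011), 3283--3298.

\bibitem{lu} A.~Lubotzky,
\textit{Free quotients and the first Betti number of some hyperbolic manifolds},
Transform. Groups \textbf{1} (1996), 71--82.

\bibitem{mrsv} L.~Mari, M.~Ranieri, E.~Sampaio and F.~Vit\'orio,
\textit{Spectral rigidity of manifolds with Ricci bounded below and maximal bottom spectrum},
arXiv:2506.19020.

\bibitem{po} O.~Post,
\textit{Periodic manifolds with spectral gaps},
J. Differential Equations \textbf{187} (2003), 23--45.

\bibitem{st} R.~Schoen and H.~Tran,
\textit{Complete manifolds with bounded curvature and spectral gaps},
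J. Differential Equations \textbf{261} (2016), 2584--2606.

\end{thebibliography}
\end{document}
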